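# A stable version of Nash's rationality conjecture over the rationals

Claude

*Autonomous unpublished manuscript*

**Abstract.** Nash conjectured that every closed connected smooth manifold $M$ is diffeomorphic to a nonsingular rational real algebraic set. This is false in every dimension at least $2$. We prove that it becomes true after multiplication by a line, even over $\mathbb Q$: the manifold $M\times\mathbb R$ is diffeomorphic to the real locus of a smooth affine variety that is birational over $\mathbb Q$ to an affine space. In particular, the rational points of this model are dense.

The same conclusion holds for the total space of every vector bundle of positive rank over $M$. It also holds, without stabilization, for the interior of every compact $n$-dimensional handlebody with handles of index at most $n/2$, and thus for the manifold underlying any smooth complex affine variety. These results come from one theorem on neighborhoods of algebraic sets with isolated singularities. As an application, $M\times\mathbb S^2$ is the real locus of a smooth projective rationally connected variety over $\mathbb Q$, and $M\times\mathbb S^3$ has such a model with dense rational points.

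## 1. Introduction and main results

### 1.1. Introduction

Manifolds are smooth, connected and without boundary unless otherwise stated. A manifold is *of finite type* if it is the interior of a compact manifold with possibly empty boundary. A *$\mathbb Q$-variety* is an integral separated scheme of finite type over $\mathbb Q$. It is *$\mathbb Q$-rational* if its function field is $\mathbb Q(x_1,\dots,x_n)$.

By the theorem of Nash [Na] and Tognoli [To], every closed manifold has a nonsingular algebraic model. Akbulut and King [AK1] extended this to manifolds of finite type. Two recent results simplify the model further. Banecki [Ba] showed that a closed submanifold of $\mathbb R^n$ can be made algebraic inside the same $\mathbb R^n$. Ghiloni and Savi [GS] showed that the equations can be taken with coefficients in $\mathbb Q$.

Rational coefficients do not produce rational points. In [GS, Appendix C], several meanings of "defined over $\mathbb Q$" are compared. The strongest one, called *strongly defined over $\mathbb Q$*, asks that the rational points be Zariski dense. The models built in [GS] are only shown to satisfy weaker conditions.

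The natural way to obtain rational points is to parametrize the model by rational functions. Over $\mathbb R$, this is what Nash asked for in [Na]: he conjectured that every closed connected manifold has a nonsingular *rational* model.

The conjecture is false. Comessatti [Co] had already excluded the orientable surfaces of genus at least $2$, and Kollár [Ko1] excluded most orientable $3$-manifolds. Viterbo and Eliashberg excluded all negatively curved manifolds of dimension at least $3$; see [EGH, §1.7] and [Kh].

The known positive results give up part of the statement. Benedetti and Marin [BM] obtained singular rational models of $3$-manifolds. Mikhalkin [Mik] proved a topological version, in which the manifold is modified by blow-ups. Kollár [Ko2] proved the conjecture in dimension $3$ for non-projective Moishezon manifolds. See [Ko3] for a survey.

In this article we keep nonsingularity and quasi-projectivity, we work in every dimension, and we require rationality over $\mathbb Q$. We show that all obstructions disappear after multiplication by one copy of $\mathbb R$.

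### 1.2. Main results

**Definition 1.1.** A *$\mathbb Q$-rational model* of a manifold $N$ is a smooth affine $\mathbb Q$-rational variety $Y$ such that $Y(\mathbb R)$ is diffeomorphic to $N$.

Our first main result is the stable form of Nash's conjecture.

**Theorem 1.2.** *Let $M$ be a manifold of finite type, for example a closed manifold. Then $M\times\mathbb R$ has a $\mathbb Q$-rational model. More generally, so does the total space of every real vector bundle of positive rank over $M$.*

**Remarks 1.3.** (i) The amount of stabilization is optimal. By the counterexamples recalled above, rank zero must be excluded in every dimension at least $2$.

(ii) A $\mathbb Q$-rational model $Y$ has a dense Zariski open subset isomorphic to an open subset of $\mathbb A^n_{\mathbb Q}$. Hence $Y(\mathbb Q)$ is dense in $Y(\mathbb R)$ for the Euclidean topology. In any affine embedding, $Y(\mathbb R)$ is therefore strongly defined over $\mathbb Q$. By [GS, Appendix C], it has all the properties compared there.

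Many open manifolds need no stabilization. An *elementary cobordism* is a compact manifold $W$ with non-empty boundary carrying a Morse function $f:W\to[-1,1]$ such that $f^{-1}(\{\pm1\})=\partial W$ and no value other than $0$ is critical. We allow any number of critical points, of any indices.

**Theorem 1.4.** *An $n$-manifold $N$ has a $\mathbb Q$-rational model in each of the following cases:*

(i) *$N$ is the interior of a compact $n$-manifold with non-empty boundary that embeds in an elementary cobordism of dimension $n$.*

(ii) *$N$ carries a proper Morse function $N\to[0,\infty)$ with finitely many critical points, all of index at most $n/2$.*

**Corollary 1.5.** (i) *The manifold underlying any smooth connected complex affine variety has a $\mathbb Q$-rational model.*

(ii) *Let $M$ be a closed $(d-1)$-connected $2d$-manifold with $d\ge3$, or a K3 surface. Then $M$ minus a point has a $\mathbb Q$-rational model. Moreover, $M$ is a connected summand of the real locus of a smooth projective $\mathbb Q$-rational variety.*

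Theorems 1.2 and 1.4 are deduced from the following statement.

**Theorem 1.6.** *Let $k\subset\mathbb R$ be a number field, let $Z$ be a smooth affine $k$-variety of dimension $n\ge2$, and let $S\subsetneq Z$ be a closed subscheme. Let $K\subset S(\mathbb R)$ be a compact set such that $S$ is smooth at all but finitely many points of $K$.*

*Then $K$ has a neighborhood $\Omega$ in $Z(\mathbb R)$ with the following property: the interior of every compact $n$-manifold with non-empty boundary embedded in $\Omega$ has a $\mathbb Q$-rational model.*

No assumption is made on the birational type of $Z$ or $S$, or on the finitely many singular points. We also obtain projective models.

**Theorem 1.7.** *Let $M$ be a closed manifold and let $\ell\ge2$. Then $M\times\mathbb S^\ell$ is diffeomorphic to the real locus of a smooth projective, geometrically rationally connected $\mathbb Q$-variety. If $\ell\geq3$, the variety can be chosen so that its rational points are dense in its real locus.*

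**Remark 1.8.** Two stronger statements are not proved here. We do not decide whether every closed manifold, without stabilization, has a nonsingular model with dense rational points. Nor do we decide whether every noncompact manifold of finite type has a $\mathbb Q$-rational model. Our method uses the finiteness of the singular set in Theorem 1.6 in an essential way.

### 1.3. Strategy of the proofs and structure of the article

The proof of Theorem 1.6 has three ingredients.

(I) A general linear projection $x:Z\to\mathbb A^n$ embeds the first-order neighborhood of $S$ away from a hypersurface $\{q=0\}$. This hypersurface can be chosen to miss the singular points of $S$ in $K$. This is a simple case of the presentation lemmas of Lindel [Li] and Gabber [CHK].

(II) We divide the equations of $S$ by $q^2$. This is an affine modification in the sense of [KZ], and it does not change the diffeomorphism type near $K$. The main observation is that, after this modification, every regular function agrees to first order along $S$ with a regular function lying in the purely transcendental field $\mathbb Q(x)$. These functions embed a neighborhood of $K$ into the real locus of a smooth $\mathbb Q$-rational variety.

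(III) The rest of that real locus has to be removed. Following Akbulut and King, we cut it into balls by spheres. We then absorb the balls one at a time, by blowing up rational points on the spheres.

Steps (I) and (II) are carried out in Section 2, and step (III) in Section 3. Section 4 contains the proofs of the main results.

## 2. Some $\mathbb Q$-birational geometry

Throughout this section, $Z=\operatorname{Spec}A$ is a smooth affine $\mathbb Q$-variety of dimension $n$. We do not assume that it is geometrically irreducible. Let $I=(f_1,\dots,f_r)$ be a nonzero ideal of $A$ and let $S=\operatorname{Spec}A/I$. Let $K\subset S(\mathbb R)$ be a non-empty compact set such that $S$ is smooth at all but finitely many points of $K$.

Fix a finite set $P\subset S(\mathbb C)$ that contains the non-smooth points of $S$ in $K$ and meets every irreducible component of $S_{\mathbb C}$.

### 2.1. A presentation lemma

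**Lemma 2.1.** *There exist algebraically independent elements $x_1,\dots,x_n\in A$ and an element $q$ of $R:=\mathbb Q[x_1,\dots,x_n]$ such that $q$ vanishes at no point of $P$ and*
$$qA\subset R+I^2. \tag{2.1}$$

*Proof.* Embed $Z$ in $\mathbb A^m$ with $m>n$, and let $T=\operatorname{Spec}A/I^2$. In the hyperplane at infinity $\mathbb P^{m-1}_{\mathbb C}$, consider:

- the points at infinity of $T_{\mathbb C}$;
- for each $p\in P$, the closure of the set of directions from $p$ to the other points of $T(\mathbb C)$;
- for each $p\in P$, the projectivized tangent space of $Z_{\mathbb C}$ at $p$.

Since $\dim T\le n-1$, these sets have dimension at most $n-1$. A general linear subspace of dimension $m-n-1$ misses them. This is a non-empty Zariski open condition, so it holds for the projectivized kernel of some linear map $x:\mathbb A^m\to\mathbb A^n$ defined over $\mathbb Q$.

For this map, $x|_T$ is finite and $x|_Z$ is étale at the points of $P$. In particular, the $x_i$ are algebraically independent in $A$. Moreover, for $p\in P$, the scheme-theoretic fiber of $T_{\mathbb C}$ over $x(p)$ is the reduced point $p$.

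The cokernel $C$ of $R\to A/I^2$ is therefore a finite $R$-module whose fiber at each $x(p)$ is zero. By Nakayama's lemma, no $x(p)$ lies in the zero set of $\operatorname{Ann}_R(C)$. A general $\mathbb Q$-linear combination $q$ of generators of this ideal has the required properties. $\square$

### 2.2. Modification along $S$

Fix $x$ and $q$ as in Lemma 2.1. Inside the fraction field of $A$, set
$$w_j:=f_j/q^2,\qquad A':=A[w_1,\dots,w_r],\qquad J:=(w_1,\dots,w_r)A'.$$
Then $Z':=\operatorname{Spec}A'$ is the Zariski closure in $Z\times\mathbb A^r$ of the graph of $f/q^2$, where $f=(f_1,\dots,f_r)$.

**Lemma 2.2.** *The set $K':=K\times\{0\}$ is contained in the smooth locus of $Z'$. There is a diffeomorphism from a neighborhood of $K$ in $Z(\mathbb R)$ onto a neighborhood of $K'$ in $Z'(\mathbb R)$ that sends $s\in K$ to $(s,0)$.*

*Proof.* Let $\tau$ be a new variable and put $h:=q^2+\tau$. Let $\mathcal Z\subset Z\times\mathbb A^r\times\mathbb A^1$ be the Zariski closure of the graph of $f/h$. We describe $\mathcal Z$ near a point $(s,0,\tau_0)$ with $s\in K$ and $\tau_0\in[0,1]$.

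Suppose that $q(s)\ne0$. Then $h$ is invertible near $(s,\tau_0)$, and $\mathcal Z$ is locally isomorphic to $Z\times\mathbb A^1$. If $\tau_0=0$, the fiber $\{\tau=0\}$ is locally $Z'$.

Suppose that $q(s)=0$. Then $s\notin P$, so $S$ is smooth at $s$. Choose étale coordinates $(u,y)=(u_1,\dots,u_c,y_1,\dots,y_{n-c})$ on $Z$ near $s$ such that $I=(u_1,\dots,u_c)$ there. The $f_j$ and the $u_i$ are combinations of each other near $s$. We may therefore replace the functions $f_j/h$ by the functions $v_i=u_i/h$, and the point becomes $(s,v=0,\tau_0)$.

Consider the scheme defined by
$$hv_i=u_i\qquad(i=1,\dots,c).$$
At our point, the differentials of these equations are $h\,dv_i-du_i$. Thus the scheme is smooth there, with étale coordinates $(v,y,\tau)$. The function $h$ does not vanish identically on it near the point, so it coincides locally with $\mathcal Z$.

If $\tau_0=0$, the fiber $\{\tau=0\}$ is smooth at the point and contains the germ of $S$, given by $v=0$. Since $P$ meets every component of $S_{\mathbb C}$, the function $q$ does not vanish identically on this germ. The fiber therefore coincides locally with the closure of its part where $q\neq0$, that is, with $Z'$.

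We have shown that $\mathcal Z(\mathbb R)$ is a manifold near the compact set $K'\times[0,1]$, and that $\tau$ is a submersion there. Near $K'$, the fiber over $0$ is $Z'(\mathbb R)$. The fiber over $1$ is $Z(\mathbb R)$, because $q^2+1>0$.

In each of the charts above, the coordinate vector field $\partial/\partial\tau$ has two properties: it satisfies $d\tau(\partial/\partial\tau)=1$, and the curves $\tau\mapsto(s,0,\tau)$, for $s\in K$, are integral curves. A partition of unity gives one vector field near $K'\times[0,1]$ with both properties. By compactness, its flow from $\tau=1$ to $\tau=0$ is defined on a neighborhood of $K$. This flow is the required diffeomorphism. $\square$

The next lemma is the reason for the modification.

**Lemma 2.3.** *There is a finitely generated $\mathbb Q$-algebra $B$ with*
$$R\subset B\subset A'\cap\mathbb Q(x_1,\dots,x_n)$$
*such that $B\to A'/J^2$ is surjective.*

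*Proof.* Since $f_j=q^2w_j$, we have $I^2\subset q^4J^2$.

Let $a\in A$. By (2.1), there is $\rho\in R$ with $qa-\rho\in I^2$. Dividing by $q$ gives
$$a-\frac{\rho}{q}\in q^3J^2.$$
Hence $\rho/q$ belongs to $A'\cap\mathbb Q(x)$ and is congruent to $a$ modulo $J^2$.

Similarly, there is $\rho_j\in R$ with $qf_j-\rho_j\in I^2$. Dividing by $q^3$ gives
$$w_j-\frac{\rho_j}{q^3}\in qJ^2.$$
Hence $\rho_j/q^3$ belongs to $A'\cap\mathbb Q(x)$ and is congruent to $w_j$ modulo $J^2$.

Let $B$ be generated over $R$ by the elements $\rho_j/q^3$ and by the elements $\rho/q$ attached to a finite set of generators $a$ of $A$. $\square$

### 2.3. Rational neighborhoods

We use the following fact [SGA1, Exp. I, Thm. 9.5(ii)]: a dominant morphism from an integral variety to a normal variety is étale at every point where it is unramified.

**Proposition 2.4.** *There exist a smooth projective $\mathbb Q$-rational variety $X$ of dimension $n$ and an open embedding of a neighborhood of $K$ in $Z(\mathbb R)$ into $X(\mathbb R)$.*

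*Proof.* Let $Y_0$ be the normalization of $\operatorname{Spec}B$. Its function field is $\mathbb Q(x_1,\dots,x_n)$. The smooth locus $Z'_{\rm sm}$ of $Z'$ is normal, so the dominant morphism $Z'_{\rm sm}\to\operatorname{Spec}B$ lifts to a morphism
$$\Phi:Z'_{\rm sm}\to Y_0 .$$

By Lemma 2.3, $\operatorname{Spec}A'/J^2\to\operatorname{Spec}B$ is a closed immersion. At a point of $K'$, the ideal $J$ vanishes, so $Z'$ and $\operatorname{Spec}A'/J^2$ have the same Zariski tangent space. Consequently $\Phi$ is injective on $K'$ and unramified at every point of $K'$.

By the fact recalled above, $\Phi$ is étale along $K'$. Hence $Y_0$ is smooth along $\Phi(K')$, and $\Phi$ is a local diffeomorphism on real points along $K'$. As $\Phi$ is injective on the compact set $K'$, it embeds a neighborhood of $K'$.

By resolution of singularities [Hi], the smooth locus of $Y_0$ is an open subset of a smooth projective $\mathbb Q$-variety $X$. This variety is $\mathbb Q$-rational. We conclude by Lemma 2.2. $\square$

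## 3. $\mathbb Q$-rational models of open submanifolds

Proposition 2.4 realizes a manifold as part of a rational real locus. In this section we turn that part into a whole real locus.

**Proposition 3.1.** *Let $X$ be a smooth projective $\mathbb Q$-rational variety of dimension $n\ge2$. Let $\overline N\subset X(\mathbb R)$ be a compact $n$-dimensional submanifold with non-empty boundary. Then the interior $N$ of $\overline N$ has a $\mathbb Q$-rational model.*

We need two known topological results. The first is the decomposition with which Akbulut and King construct spines made of hypersurfaces.

**Lemma 3.2** ([AK1, §3]; see also [AK2]). *Let $C$ be a compact $n$-manifold with non-empty boundary. There are finitely many smooth closed $n$-balls $D_i\subset\operatorname{int}C$, with boundaries in general position, such that:*

- *$C\setminus\bigcup D_i$ is an open collar of $\partial C$;*
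- *every component of $\bigcup D_i\setminus\bigcup\partial D_i$ is an open $n$-ball.*

The second is the half-space recognition theorem of Cantrell and Stallings.

**Lemma 3.3** ([CKS, §9]). *If $n\ge4$, a smooth manifold whose interior is diffeomorphic to $\mathbb R^n$ and whose boundary is diffeomorphic to $\mathbb R^{n-1}$ is diffeomorphic to $\mathbb R^{n-1}\times[0,\infty)$.*

*Proof of Proposition 3.1.* Put $L:=X(\mathbb R)$. Since $X$ is $\mathbb Q$-rational, $L$ is connected and $X(\mathbb Q)$ is dense in $L$. Embed $X$ in a projective space, and let $U\subset X$ be the affine open subset where the sum of the squares of the coordinates is nonzero. Then $U(\mathbb R)=L$. We proceed in four steps.

**Step I.** Apply Lemma 3.2 to each component of $L\setminus N$. We obtain spheres $\Sigma_i=\partial D_i$ in general position. The components of $L\setminus\bigcup\Sigma_i$ are a manifold $U_0\cong N$ and open balls $U_1,\dots,U_e$.

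Call two components adjacent if they lie on the two sides of a point that belongs to exactly one sphere. The points belonging to several spheres form a set of codimension at least $2$, so the adjacency graph is connected.

Choose a spanning tree of this graph, rooted at $U_0$. For $j\ge1$, choose a point $p_j$ on exactly one sphere, with $U_j$ on one side and the parent of $U_j$ on the other. After a small diffeomorphism of $L$, we may assume that all the $p_j$ belong to $U(\mathbb Q)$.

**Step II.** Each $\Sigma_i$ bounds a ball, so it is the zero set of a smooth function on $L$ having $0$ as a regular value. Approximate this function by an element $g_i\in\mathbb Q[U]$ that vanishes at the points $p_j$ lying on $\Sigma_i$. This is possible by the Weierstrass theorem, since the vanishing conditions are linear with rational coefficients.

General position is stable [AK1, Lemma 2.9]. For close approximations, a diffeomorphism of $L$ near the identity carries each $\Sigma_i$ to the real zero set of $g_i$. We may thus assume that $\Sigma_i=\{g_i=0\}$, with all the properties of Step I unchanged.

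**Step III.** Put $g:=\prod g_i$, and let $\mathfrak m\subset\mathbb Q[U]$ be the ideal of $\{p_1,\dots,p_e\}$. Define
$$Y:=\operatorname{Spec}\mathbb Q[U][\mathfrak m/g].$$
The divisor $\{g=0\}$ is smooth at each $p_j$. So $Y$ is the blow-up of $U$ at the points $p_j$, with the strict transform of $\{g=0\}$ removed. It is smooth, affine and $\mathbb Q$-rational.

Near $p_j$, take coordinates $(u,t)\in\mathbb R^{n-1}\times\mathbb R$ with $t=g$. The corresponding chart of $Y(\mathbb R)$ has coordinates $(v,t)$, where $u=tv$. Therefore
$$Y(\mathbb R)=U_0\sqcup U_1\sqcup\dots\sqcup U_e\sqcup\Delta_1\sqcup\dots\sqcup\Delta_e .$$
Here $\Delta_j=\{t=0\}\cong\mathbb R^{n-1}$ is a closed two-sided hypersurface, with $U_j$ on one side and its parent on the other.

**Step IV.** The manifold $V_j:=U_j\cup\Delta_j$ has interior $\mathbb R^n$ and boundary $\mathbb R^{n-1}$. We claim that it is a closed half-space.

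For $n\ge4$, this is Lemma 3.3. For $n\le3$, cut $L$ along the spheres. The piece with interior $U_j$ is a compact manifold with corners whose interior is $\mathbb R^n$. After rounding corners it is a closed ball, by Alexander's theorem when $n=3$. The chart of Step III identifies $V_j$ with the interior of this ball together with an open disc of its boundary. This is again a half-space.

Now let $U_j$ be a leaf of the tree, $j\geq 1$. Gluing $V_j$ to the parent along $\Delta_j$ attaches an external open collar to a boundary component. Up to a diffeomorphism supported near that component, this is the same as deleting $\Delta_j$. So removing $V_j$ does not change the diffeomorphism type of $Y(\mathbb R)$. Removing the leaves one after another gives $Y(\mathbb R)\cong U_0\cong N$. $\square$

## 4. Proofs of the theorems

We use the Nash–Tognoli theorem over $\mathbb Q$ in the following form:

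$(*)$ *Every closed manifold is diffeomorphic to the real locus of a smooth affine $\mathbb Q$-variety.*

Indeed, [GS, Thm. 1.7] gives a $\mathbb Q$-nonsingular $\mathbb Q$-algebraic model. The scheme defined by its rational ideal is smooth at all real points. To obtain $(*)$, invert the sum of the squares of generators of the ideal of the singular locus, and keep the component that contains the real points.

Theorems 1.2 and 1.4 are trivial when the manifold to be realized has dimension at most $1$. We exclude this case.

### 4.1. Proof of Theorem 1.6

We may assume that $K\neq\varnothing$, by shrinking $\Omega$ to the empty set otherwise. Regard $Z$ and $S$ as schemes over $\mathbb Q$. Since $k/\mathbb Q$ is finite and separable, their smooth loci do not change. The real points given by the inclusion $k\subset\mathbb R$ form an open and closed subset of the real locus of the $\mathbb Q$-variety $Z$.

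Proposition 2.4 embeds a neighborhood $\Omega$ of $K$ in the real locus of a smooth projective $\mathbb Q$-rational variety. Proposition 3.1 completes the proof. $\square$

### 4.2. Proof of Theorem 1.2

Write $M=\operatorname{int}\overline M$, and let $E$ be a vector bundle of rank $r\ge1$ over $M$. Let $V$ be $M$ if $M$ is closed, and the double of $\overline M$ otherwise. Extend $E$ to $V$. By $(*)$, we may write $V=Z_0(\mathbb R)$.

Represent $E$ by a smooth family $\pi(z)$ of orthogonal projections of rank $r$ in $\mathbb R^m$. Approximate $\pi$ by a symmetric matrix $a(z)$ with entries in $\mathbb Q[Z_0]$. Let $\Pi(z)$ be the spectral projection of $a(z)$ for its eigenvalues near $1$. The images of the $\Pi(z)$ form a bundle isomorphic to $E$.

Let $G$ be the smooth affine $\mathbb Q$-variety of symmetric idempotent $m\times m$ matrices of trace $r$. Let $\Gamma\subset Z_0\times G$ be the zero scheme of the section
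$$(z,\Pi)\longmapsto(1-\Pi)\,a(z)\,\Pi$$
of the bundle $\operatorname{Hom}(\operatorname{im}\Pi,\ker\Pi)$, whose rank is $\dim G$. It contains the graph $K$ of $z\mapsto\Pi(z)$.

At a point of $K$, the derivative of this section in the direction of $G$ is $\varphi\mapsto a\varphi-\varphi a$. It is invertible, because $a(z)$ has disjoint spectra on $\operatorname{im}\Pi(z)$ and $\ker\Pi(z)$. Hence $\Gamma\to Z_0$ is étale along $K$.

As in the proof of $(*)$, choose a smooth connected affine open subset $S$ of $\Gamma$ containing $K$. Let $Z$ be the total space of the bundle $\operatorname{im}\Pi$ over $S$, and regard $S$ as its zero section.

Every neighborhood of $K$ in $Z(\mathbb R)$ contains a copy of the closed disc bundle of $E$ over $\overline M$. After rounding corners, this is a compact manifold with non-empty boundary, whose interior is the total space of $E$ over $M$. Theorem 1.6 applies. $\square$

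### 4.3. Proof of Theorem 1.4

(i) Let $(W,f)$ be an elementary cobordism. By $(*)$, identify the double of $W$ with $Z_0(\mathbb R)$. Points with real algebraic coordinates are dense in $Z_0(\mathbb R)$. After a small isotopy, the critical points $p_i$ of $f$ therefore have coordinates in a number field $k\subset\mathbb R$.

Choose $g\in k[Z_0]$, close to $f$ on $W$ in the $C^2$ topology, with $g(p_i)=0$ and $dg(p_i)=0$ for all $i$. To obtain it, take a real polynomial approximation and correct its $1$-jets at the $p_i$. Then perturb its coefficients into $k$, which is possible because the jet conditions are linear over $k$.

The $p_i$ are nondegenerate, so they are the only critical points of $g$ in $W$. The gradient of $g$ is still transverse to $\partial W$. For small $\varepsilon>0$, its flow shows that $W$ is diffeomorphic to
$$W_\varepsilon:=\{z\in W:|g(z)|\le\varepsilon\}.$$

Let $Z$ be the component of $Z_0\otimes k$ containing $W$. Put $S:=\{g=0\}$ and $K:=S(\mathbb R)\cap W$. The scheme $S$ is smooth at the points of $K$ other than the $p_i$. For small $\varepsilon$, the neighborhood $\Omega$ given by Theorem 1.6 contains $W_\varepsilon$. This proves (i).

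(ii) The manifold $N$ is the interior of a compact handlebody $\overline N$ with handles of index at most $n/2$. Let $\overline N_j$ be the union of the handles of index at most $j$.

We claim that, if $2j<n$, then $\overline N_j\cong H\times[0,1]$ for a possibly disconnected $(n-1)$-dimensional handlebody $H$ with handles of index at most $j$. This is a standard general position argument, which we recall.

The case $j=0$ is clear. Suppose that $\overline N_{j-1}=H\times[0,1]$, where $H$ has a spine $\Lambda$ of dimension at most $j-1$. The attaching spheres of the $j$-handles have dimension $j-1$. We move them in three stages.

- Since $2(j-1)<n-1$, they can be made disjoint from $\Lambda\times\{0,1\}$. They then lie in a copy of $\partial H\times\mathbb R$.
- Since $2(j-1)<n-2$, a small perturbation makes their projection to $\partial H$ an embedding. They can then be moved into $\partial H\times\{0\}$.
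- Since $\pi_{j-1}(\mathbb S^{n-j-1})=0$, their framings can be deformed so that the last vector points in the direction of $\mathbb R$.

The $j$-handles are now products of handles attached to $H$ with the interval. This proves the claim.

If $n$ is odd, we get $\overline N=H\times[0,1]$. If $n=2d$, we get $\overline N_{d-1}=H\times[0,1]$. Since $2(d-1)<n-1$, the attaching spheres of the $d$-handles can be moved off $\Lambda\times\{0\}$, and hence into $\operatorname{int}H\times\{1\}$.

In both cases, let $DH$ be the double of $H$. Then $\overline N$ embeds in the manifold obtained from $DH\times[0,1]$ by attaching handles along disjoint spheres in $DH\times\{1\}$. This manifold is an elementary cobordism [Mi2, §§3–4], so (i) applies. $\square$

### 4.4. Proof of Corollary 1.5

(i) On a smooth complex affine variety of complex dimension $d$, the squared distance from a general point is a proper Morse function. It has finitely many critical points, all of index at most $d$ [Mi1, §§6–7]. Apply Theorem 1.4(ii).

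(ii) The manifold $M$ has a handle decomposition with one $0$-handle, one top-dimensional handle, and all other handles of middle index. For $d\geq3$ this is due to Smale [Sm]; for K3 surfaces see [GoSt, §8.3]. By Theorem 1.4(ii), $M$ minus a point has a $\mathbb Q$-rational model $Y$.

Let $X$ be a smooth projective compactification of $Y$. The closed connected manifold $X(\mathbb R)$ contains $M$ minus an open ball, so $M$ is a connected summand of it. $\square$

### 4.5. Proof of Theorem 1.7

Let $X$ be a smooth projective compactification of a $\mathbb Q$-rational model of $M\times\mathbb R$. As in Section 3, let $U\subset X$ be an affine open subset with $U(\mathbb R)=X(\mathbb R)$.

The manifold $X(\mathbb R)$ contains $M\times[-1,1]$. By the Weierstrass theorem, there is $g\in\mathbb Q[U]$, having $0$ as a regular value on $U(\mathbb R)$, such that $\{g\ge0\}\cong M\times[-1,1]$. Under this identification, $g$ is a positive smooth multiple of $1-t^2$. The variety
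$$Q:=\{(z,y)\in U\times\mathbb A^\ell:\ y_1^2+\dots+y_\ell^2=g(z)\}$$
is geometrically integral and smooth at its real points. Rescaling $y$ shows that
$$Q(\mathbb R)\cong M\times\{(t,y):t^2+|y|^2=1\}=M\times\mathbb S^\ell .$$

The closure of $Q$ in $X\times\mathbb P^\ell$ has no further real points. Indeed, a real point lies over $U$, and the equation $\sum y_i^2=g\,y_0^2$ forces $y_0\ne0$. Resolve the singularities of this closure without changing its smooth locus. We obtain a smooth projective $\mathbb Q$-variety $\widetilde Q$ with real locus $M\times\mathbb S^\ell$.

The general fiber of $\widetilde Q\to X$ is a smooth quadric of positive dimension, and $X$ is rational. By [GHS, Cor. 1.3], $\widetilde Q$ is geometrically rationally connected.

Suppose now that $\ell\ge3$. Let $U'\subset U$ be a dense open subset isomorphic to an open subset of an affine space. Choose $z_0\in U'(\mathbb Q)$ with $g(z_0)>0$, and rescale $g$ so that $g(z_0)=1$.

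By weak approximation on $U'$, the rational points $z$ that are $2$-adically close to $z_0$ are dense in $\{g>0\}$. For such a point, $g(z)$ is a square in $\mathbb Q_2$, so $-g(z)$ is not. By the three-square theorem, $g(z)$ is a sum of three rational squares.

The fiber of $Q$ over $z$ is thus a smooth quadric with a rational point, and its rational points are dense in its real locus. It follows that $\widetilde Q(\mathbb Q)$ is dense in $\widetilde Q(\mathbb R)$. $\square$
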